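# The MacWilliams Angle and the Distance of Long Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical and quantum MacWilliams transforms are spin rotations whose Euler angle depends only on the number of local error symbols. We show that this angle determines exactly the relative distance at which the MacWilliams linear program stops admitting long codes, and we compute that threshold in every local dimension. It is $1-\ln2$ for qubits and $0.4010\ldots$ for qutrits, and it bounds all quantum codes, including degenerate and nonadditive ones. Shadows then take us below the threshold. Long qubit codes have $d/n<0.3053$, and long binary self-dual codes have $d/n<0.1647$.

*Introduction.—* The strongest general limits on long codes come from weight enumerators. The MacWilliams identity and positivity give Delsarte's linear program [1,2], and explicit dual solutions give the classical asymptotic bounds [3,4]. For binary self-dual codes, invariant theory and shadows do better [5,6]. The record there is $d/n\lesssim(1-5^{-1/4})/2$, proved by Krasikov and Litsyn for doubly even codes [7] and by Rains in general [8]. Exact limits are very recent. Following work on sphere packing [9], Salmon showed that the binary program reaches rate one half at relative distance $\frac12-\frac1\pi$ [10], and then found its whole rate curve [11].

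Quantum codes have a similar program, due to Shor, Laflamme and Rains [12–14]. The first Ashikhmin–Litsyn curve for qubits reaches zero rate near $0.316$ [15], and Zhang and Chen have recently lowered the linear-programming curves for general codes [16]. Rains proved $d/n\lesssim(1-D^{-2})/2$ in local dimension $D$, and $d/n\lesssim(3-\sqrt3)/4$ for qubits [8]. To our knowledge, the exact limit has not been known for any quantum theory or nonbinary alphabet.

Kubischta and Teixeira [17] placed all of these transforms in one family. With $N$ local symbols, the transform is a Wigner-$D$ matrix with Euler angle $\beta=2\arccos(N^{-1/2})$, and shadows are phase twists of it. (The link between Krawtchouk polynomials and $\mathrm{SU}(2)$ goes back to Koornwinder [18].) Their result identifies the transform, and leaves open which positivity structures its space can hold.

This Letter turns that identification into a sharp bound. Because the rotation is the same at every length, the limit $n\to\infty$ reduces to one boundary-value problem on the Bloch sphere. Its solution gives the exact threshold $\delta_N$ for every $N$. We then use the finite groups generated by the two shadow twists to go further. Table I lists the results.

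| Theory | $N$ | Ref. [8] | MacWilliams threshold $\delta_N$ | With shadows |
|---|---|---|---|---|
| Binary self-dual | 2 | 0.1656 | $\frac12-\frac1\pi=0.1817$ [10] | $<0.1647$ |
| Qubit | 4 | 0.3170 | $1-\ln2=0.3069$ | $<0.3053$ |
| Qutrit | 9 | 0.4444 | $0.4010$ | |
| Qudit, $D=4$ | 16 | 0.4688 | $0.4414$ | |

**Table I.** Upper bounds on $\limsup d/n$, rounded. No argument using only the MacWilliams constraints can improve the fourth column.

*Kinematics on the Bloch sphere.—* Fix a real number $N\ge2$. In counting coordinates, a spin-$n/2$ vector is a form $F=\sum_jF_jx^{n-j}y^j$. We abbreviate $F(1,z)$ to $F(z)$. Its transform is

$$\widehat F=F\circ U,\qquad U(x,y)=\frac{(x+(N-1)y,\;x-y)}{\sqrt N}.$$

Let $\nu_j=\binom nj(N-1)^j$. In the orthonormal coordinates $F_j/\sqrt{\nu_j}$, this is the real symmetric involution $i^nD^{n/2}(\frac\pi2,\beta,\frac\pi2)$ of Ref. [17]. It is therefore self-adjoint for $\langle F,G\rangle=\sum_jF_jG_j/\nu_j$.

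Place $z$ on the unit sphere at polar angle $2\arctan(\sqrt{N-1}\,|z|)$ and azimuth $\arg z$. Then $U$ acts as the half-turn

$$z\mapsto z'=\frac{1-z}{1+(N-1)z}.$$

It exchanges the points $0$ and $1$, which are an angle $\beta$ apart. With $\varphi(z)=\frac12\ln(1+(N-1)|z|^2)$ we have

$$\widehat F(z)=\Big(\frac{1+(N-1)z}{\sqrt N}\Big)^nF(z'),\qquad \varphi(z)=\varphi(z')+\ln\frac{|1+(N-1)z|}{\sqrt N}.\tag{1}$$

Let $\Omega=\{|z|<1,\ |z'|<1\}$ be the set of points within angle $\beta$ of both $0$ and $1$. Let $\tau$ be the continuous function that vanishes off $\Omega$ and satisfies $\nabla^2\tau=-\frac12$ on $\Omega$, where $\nabla^2$ is the Laplacian of the sphere. Then $\tau\ge0$ and $\tau(z')=\tau(z)$. Since $\nabla^2\varphi=\frac12$, the function

$$u=\varphi+\tau-\ln\sqrt N$$

is harmonic in $\Omega$, and it vanishes on $|z|=1$. We define the *threshold* $\delta_N$ to be the radial derivative of $u$ at $z=1$, taken from inside $\Omega$.

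Write $\sqrt N=2\cos\alpha$, so that $\alpha$ is imaginary when $N>4$. Supplement A gives

$$\delta_N=\frac12-\tan\alpha\int_0^\infty\frac{\sinh2\alpha t}{\cosh2\alpha t-\cos2\alpha}\,\frac{dt}{\sinh\pi t},\tag{2}$$

read as a limit at $N=4$. In particular,

$$\delta_2=\tfrac12-\tfrac1\pi,\qquad \delta_3=\tfrac49-\tfrac1{\sqrt3\,\pi},\qquad \delta_4=1-\ln2 .$$

We will need one property of $\tau$:

$$\tau(z)\le\tau(|z|).\tag{3}$$

This is the standard polarization argument. Let $w\mapsto w^*$ be the reflection in a line through $0$ that takes $z$ to $|z|$. On the side containing $z$, it preserves the distance to $0$ and decreases the distance to $1$. So $w\in\Omega$ implies $w^*\in\Omega$ there. On that part of $\Omega$, the difference $\tau(w)-\tau(w^*)$ is harmonic with nonpositive boundary values, and (3) follows.

*Realizations.—* Call two forms $A,B$ of degree $n$ an *admissible pair* of size $K>0$ and distance $d$ if

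$$A_j,B_j\ge0,\qquad A_0=B_0=1,\qquad B=K\widehat A,\qquad B_j\le A_j\ \ (j<d).$$

Call the pair *pure* if $B_j=0$ for $0<j<d$.

The normalized Shor–Laflamme enumerators of any $((n,K,d))_D$ code form an admissible pair with $N=D^2$. They also satisfy $A_j\le B_j$ for all $j$ [12,13]. As usual, a code with $K=1$ is required to be pure, so it is a $(d-1)$-uniform state. The distance distribution $B$ of any $q$-ary code $C$ gives a pure pair with $N=q$ and $K=|C|/q^{n/2}$ [2].

**Theorem 1.** *Let $N\ge2$.*

*(a) If $\delta>\delta_N$ and $n$ is large, every admissible pair with $d\ge\delta n$ has $K<2$, and every pure one has $K<1$.*

*(b) If $0<\delta<\delta_N$, there is $\gamma>0$ with the following property. For all large $n$, and for $K=1$ or $2\le K\le e^{\gamma n}$, there is a pure admissible pair of size $K$ and distance $\lceil\delta n\rceil$ with $A_j\le B_j$ for all $j$.*

Thus quantum codes satisfy $\limsup d/n\le\delta_{D^2}$, and this is exactly where the Shor–Laflamme rate bound reaches zero. Likewise, $\delta_q$ is the half-rate point of the $q$-ary Delsarte program. The classical case $q=2$ is Salmon's theorem [10]. Our proof of (b) extends his half-disk argument, while our proof of (a) is different and handles degeneracy.

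*Above the threshold.—* The main input, proved in Supplement B, is a single form that does not depend on $n$.

**Lemma.** *For every $\delta>\delta_N$ there is a form $Q=\widehat Q$, of some degree $m\ge1$, whose coefficients are all positive and which satisfies $Q'(1)<\delta mQ(1)$.*

We also use a theorem of Scheiderer and Tan [19]. If a nonconstant form $Q$ has positive coefficients, and a form $P$ is positive on $\mathbb R_{\ge0}^2\setminus\{0\}$, then $Q^lP$ has positive coefficients for all large $l$.

Put $f(r)=\delta-rQ'(r)/(mQ(r))$. This function decreases on $[0,\infty]$, and $f(1)>0$. Fix $0<b<f(1)/2$, and let $\Gamma=[-\frac1{N-1},\infty]$. Choose a continuous function $p<2b$ on $\Gamma$ such that

$$p>b\ \text{ on }[-\tfrac1{N-1},1],\qquad p(0)<p(1),\qquad p<f\ \text{ on }[0,\infty].$$

The form $Q$ does not vanish on $\Gamma$, since $\Gamma$ is the union of $[0,\infty]$ and its image under $U$. The ratios $P/Q^s$, with $P$ a real form of degree $ms$, make up an algebra that separates points of $\Gamma$. Our conditions are open, so by the Stone–Weierstrass theorem we may take $p=P/Q^s$ with $s\ge1$.

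For $r\in[0,\infty]$ we have $r'\in[-\frac1{N-1},1]$. Hence $p(r')$, $2p(r')-p(r)$ and $f(r)-p(r)$ are all positive. Set $F=Q^lP$ and $n=m(l+s)$. For large $l$, the three forms

$$\widehat F,\qquad 2\widehat F-F,\qquad Q^{l+s}f-F$$

therefore have positive coefficients. The $j$th coefficient of $Q^{l+s}f$ is $(\delta-j/n)(Q^{l+s})_j$, so $F_j<0$ for $j\ge\delta n$. Also $F_0<\widehat F_0$, because $p(0)<p(1)$.

To reach the remaining lengths, multiply $F$ by fewer than $m$ copies of the self-dual form

$$\Pi=x+(\sqrt N-1)y .$$

This moves the sign change by less than $m$, which we absorb by starting from a slightly smaller $\delta$.

Now any admissible pair with $d\ge\delta n$ satisfies the usual inequality [15]

$$K\langle\widehat F,A\rangle=\langle F,B\rangle\le\sum_{j<d}F_jB_j/\nu_j<2\langle\widehat F,A\rangle .$$

For a pure pair the sum equals $F_0$, and $F_0<\widehat F_0\le\langle\widehat F,A\rangle$. This proves (a).

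*Below the threshold.—* Let $\|F\|=\sum_j|F_j|$, and suppose $\|F\|,\|\widehat F\|\le1$. By (1), $|F|\le e^{nu}$ on $\partial\Omega$. The maximum principle extends this bound to $\Omega$.

The rest of the unit disk lies in $\operatorname{Re}z\le0$, while the open right half-disk lies in $\Omega$. On the boundary of that remaining region we have $|F(z)|\le e^{nu(-z)}$, because $\tau\ge0$. The same bound therefore holds inside it. Together with (3), this gives $|F(z)|\le e^{nu(|z|)}$ on the whole disk, and likewise for $\widehat F$.

Since $\delta<\delta_N$, some $r<1$ has $u(r)<\delta\ln r$. Split each form into weights $j<\delta n$ (lo) and $j\ge\delta n$ (hi). Cauchy's estimate on $|z|=r$ gives $\gamma>0$ such that, for large $n$ and every $F$,

$$\|F_{\rm lo}\|+\|\widehat F_{\rm lo}\|\le e^{-\gamma n}\big(\|F_{\rm hi}\|+\|\widehat F_{\rm hi}\|\big).\tag{4}$$

Let $\Theta$ be the transform of $x^n$, so that $\Theta_j=N^{-n/2}\nu_j$. By (4) and the Hahn–Banach theorem, there are high-weight forms $X,Y$ with $|X_j|,|Y_j|\le e^{-\gamma n}\Theta_j$ such that

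$$\langle F,\Theta_{\rm lo}\rangle-\langle\widehat F,\Theta_{\rm lo}\rangle/K=\langle\widehat F,X\rangle-\langle F,Y\rangle\qquad\text{for all }F.$$

This says that the transform of $\Theta_{\rm lo}/K+X$ is $\Theta_{\rm lo}+Y$. Consequently,

$$A=x^n+\Theta_{\rm hi}/K-X,\qquad B=x^n+K(\Theta_{\rm hi}-Y)$$

satisfy $B=K\widehat A$. If $2\le K\le e^{\gamma n}$, then $0\le A_j\le B_j$ for large $n$. If $K=1$, replace both forms by their average. This proves (b).

*Shadows lower the threshold.—* Let $T=\mathrm{diag}(1,e^{2\pi i/c})$. Take $(N,c)=(4,2)$ for qubit codes, and $(N,c)=(2,4)$ for binary self-dual codes, where $A=B$ and $K=1$. These are the twists $\theta=\pi$ and $\theta=\pi/2$ of Ref. [17]. In both cases the shadow $S=A\circ TU$ has nonnegative coefficients [6,14].

**Theorem 2.** *As $n\to\infty$, qubit codes satisfy $\limsup d/n<0.3053$, and binary self-dual codes satisfy $\limsup d/n<0.1647$.*

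The group $\mathcal G=\langle U,T\rangle$ acts on the sphere as the rotation group of a triangle or an octahedron. Its $h=3$ or $h=6$ vertices form the orbit of $0$, and $[0,1]$ is an edge. For each vertex $v$, choose $g_v\in\mathcal G$ with $g_v(0)=v$. We take $g_0=1$, $g_1=U$, and $g_w=TU$ for $w=e^{2\pi i/c}$.

For every $g\in\mathcal G$, the coefficients of $A\circ g$ are bounded in modulus by

$$E_j=A_j+\widehat A_j+S_j .$$

Indeed, $g$ equals some $g_vT^k$ up to a phase, and for qubits we have listed all three vertices. For binary codes, $A$ is fixed by the group $\langle U,T^2\rangle$, which carries $0$ to every real vertex and $i$ to $-i$.

In the two cases, put

$$(\Delta,I)=\big(y(x^2-y^2),\ x^2+3y^2\big)\quad\text{or}\quad\big(xy(x^4-y^4),\ x^8+14x^4y^4+y^8\big).$$

The form $\Delta$ vanishes at the vertices, and $\mathcal G$ multiplies it by $c$th roots of unity. Both $I$ and $J=I^3/\Delta^c$ are invariant. Define

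$$\Psi(z)=h^{-1}\ln\Delta(z)+aJ(z)+\text{const},\qquad \kappa(r)=r\Psi'(r),\qquad \Lambda(r)=\ln(1+(N-1)r).$$

We will extract relations on $A$ from $e^{-n\Psi}$ by residues and saddle points, following Refs. [5,8]. The choice $a=0$ leads to Rains' constants, and the gain comes from taking $a>0$. Supplement D gives explicit $a$ and $r_a$ for which, with some $b>0$,

$$\operatorname{Re}\Psi(re^{i\theta})-\Psi(r)\ge b(1-\cos c\theta)\qquad(r_a\le r\le r_a'),\tag{5}$$

$$r_a\Lambda'(r_a)<\kappa(r_a)<0.3053\ \text{ or }\ 0.1647,\ \text{respectively}.\tag{6}$$

Here $r_a'$ is the image of $r_a$ under $U$. By (5), $\kappa'<0$ on $[r_a,r_a']$. Invariance gives

$$\Psi(r)-\Lambda(r)=\Psi(r')-\ln\sqrt N.\tag{7}$$

At the fixed point $r=1/(1+\sqrt N)$, this forces $\kappa=r\Lambda'/2$. By (6), some $r_*$ between $r_a$ and the fixed point therefore has $\kappa(r_*)=r_*\Lambda'(r_*)$. Put $r_0=r_*'$. Then $\kappa(r_0)=0$ by (7).

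Choose the constant in $\Psi$ so that $\Psi(r_0)=\ln\sqrt N$. Both $\Psi$ and $\Psi-\Lambda$ are concave in $\ln r$, so

$$\Psi\le\ln\sqrt N\ \text{ and }\ \Psi\le\Lambda\ \text{ on }[r_a,r_a'],\qquad \Psi(r_*)=\Lambda(r_*)<\ln\sqrt N.\tag{8}$$

Suppose $d\ge\delta n$ with $\delta>\kappa(r_*)$. Take $r_-<r_*$ close to $r_*$, so that $\delta_-=\kappa(r_-)<\delta$. From now on, a weight is *low* if $j\le\delta_-n$ and *high* otherwise. For low $j$, define $r_j\in[r_-,r_0]$ by $\kappa(r_j)=j/n$. Set

$$q_j=r_j^{\,j}e^{-n\Psi(r_j)},\qquad L=\sum_{j\ \rm low}E_jq_j,\qquad M=\max_{r_*\le r\le1}E_{\rm hi}(r)\,e^{-n\Lambda(r)} .$$

Supplement C proves that, for large $n$ and with constants $C,\gamma>0$ independent of the code,

$$L\le C\sqrt n\,e^{-\gamma n}M,\qquad M\le Cn\,(L+e^{-\gamma n}M).\tag{9}$$

For large $n$ these force $L=M=0$, which contradicts $A_0=1$. Hence $\limsup d/n\le\kappa(r_*)<\kappa(r_a)$, and Theorem 2 follows from (6).

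*Conclusion.—* The Euler angle fixes the asymptotic reach of the MacWilliams constraints, and degeneracy does not extend it. For qubits, Theorems 1(b) and 2 together show that the shadow inequalities strictly lower that limit.

The pairs in Theorem 1(b) are formal enumerators, so we do not claim that codes attain $\delta_N$. Nor do we claim that the constants in Theorem 2 are optimal, since we used one correction term and only circular contours. The exact threshold with shadows, and the exact quantum curve at positive rate, remain open.

## References

[1] F. J. MacWilliams, Bell Syst. Tech. J. **42**, 79 (1963).

[2] P. Delsarte, Philips Res. Rep. Suppl. **10** (1973).

[3] R. J. McEliece, E. R. Rodemich, H. Rumsey, and L. R. Welch, IEEE Trans. Inf. Theory **23**, 157 (1977).

[4] M. Aaltonen, Discrete Math. **83**, 139 (1990).

[5] C. L. Mallows, A. M. Odlyzko, and N. J. A. Sloane, J. Algebra **36**, 68 (1975).

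[6] J. H. Conway and N. J. A. Sloane, IEEE Trans. Inf. Theory **36**, 1319 (1990).

[7] I. Krasikov and S. Litsyn, IEEE Trans. Inf. Theory **46**, 274 (2000).

[8] E. M. Rains, IEEE Trans. Inf. Theory **49**, 1261 (2003); arXiv:math/0104145.

[9] OpenAI, *Ten Advances in Mathematics and Theoretical Computer Science* (2026), Chap. 1.

[10] A. Salmon, arXiv:2609.03736.

[11] A. Salmon, arXiv:2610.21263.

[12] P. Shor and R. Laflamme, Phys. Rev. Lett. **78**, 1600 (1997).

[13] E. M. Rains, IEEE Trans. Inf. Theory **44**, 1388 (1998).

[14] E. M. Rains, IEEE Trans. Inf. Theory **45**, 2361 (1999).

[15] A. Ashikhmin and S. Litsyn, IEEE Trans. Inf. Theory **45**, 1206 (1999).

[16] Y.-X. Zhang and J.-L. Chen, arXiv:2611.35732.

[17] E. Kubischta and I. Teixeira, arXiv:2607.27173.

[18] T. H. Koornwinder, SIAM J. Math. Anal. **13**, 1011 (1982).

[19] C. Scheiderer and C. Tan, *A Positivstellensatz for forms on the positive orthant*, arXiv:1701.01585.

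[20] V. De Angelis, Int. J. Math. Math. Sci. **2003**, 1003 (2003).

[21] W. Bergweiler and A. Eremenko, Ann. Acad. Sci. Fenn. Math. **40**, 375 (2015).

# Supplemental Material

## A. Evaluating the Threshold

On the strip $0<\operatorname{Re}\xi<1$, put

$$z=\frac{\sin\alpha(1-\xi)}{\sin\alpha(1+\xi)} .$$

When $N=4$, replace each $\sin\alpha s$ by $s$. The addition formulas give

$$z(\xi)'=z(1-\xi),\qquad \frac{1+(N-1)z}{\sqrt N}=\frac{\sin\alpha(2-\xi)}{\sin\alpha(1+\xi)},$$

where the prime again denotes the half-turn. The strip is mapped into $\Omega$, and its two sides are mapped into $|z|=1$ and $|z'|=1$.

It follows from (1) that $H=u+\ln|\sin\alpha(1+\xi)|$ has boundary values $g(t)=\ln|\sin\alpha(1+it)|$ on both sides. It is harmonic and grows at most linearly, so for $0<s<1$ it is the Poisson integral

$$H(s)=\int_{-\infty}^\infty g(t)\,\frac{\sin\pi s\,\cosh\pi t}{\cosh^2\pi t-\cos^2\pi s}\,dt .$$

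The kernel has integral one. Subtracting $g(0)$, letting $s\to0$ and integrating by parts gives

$$H'(0)=2\int_0^\infty\frac{g'(t)}{\sinh\pi t}\,dt,\qquad g'(t)=\frac{\alpha\sinh2\alpha t}{\cosh2\alpha t-\cos2\alpha}.$$

At $\xi=0$ we have $dz/d\xi=-2\alpha\cot\alpha$ and $du/d\xi=H'(0)-\alpha\cot\alpha$. Their ratio is (2).

For $N=4$, the integral $\int_0^\infty t\,dt/((1+t^2)\sinh\pi t)=\ln2-\frac12$ gives $\delta_4=1-\ln2$. For $N=2,3$, the integrand in (2) is rational in $\cosh2\alpha t$, and partial fractions give the stated values. For $N=4\cosh^2\eta>4$, a Fourier expansion of $g$ gives

$$\delta_N=\frac12-\tanh\eta\sum_{k\ge1}e^{-2k\eta}\tanh k\eta .$$

## B. A Positive Self-Dual Form

We prove the Lemma using the following criterion of De Angelis [20,21]. Suppose a real polynomial $Q$ has positive first two and last two coefficients, and $|Q(z)|<Q(|z|)$ for all $z\notin[0,\infty)$. Then all large powers of $Q$ have positive coefficients.

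The idea of building such polynomials from a potential is due to Bergweiler and Eremenko [21]. Here we must also keep exact self-duality.

*Larger caps.* For $\rho>1$, let $\Omega_\rho=\{|z|<\rho,\ |z'|<\rho\}$, and define $\tau_\rho$ from $\Omega_\rho$ as we defined $\tau$ from $\Omega$. It also satisfies (3). The function $V=\varphi+\tau_\rho$ is subharmonic, and it is harmonic in $\Omega_\rho\supset[0,\rho)$.

The maximum principle gives $V\le\varphi(\rho)$ on $\Omega_\rho$. Using the symmetry $z\mapsto z'$ and the maximum principle on $\Omega$, we get

$$0\le\tau_\rho-\tau\le\varphi(\rho)-\varphi(1).$$

Reflection across $|z|=\rho$ extends $V-\varphi(\rho)$ harmonically to a fixed neighborhood of $1$. As $\rho\downarrow1$, these extensions converge uniformly to the reflected extension of $u$. Hence $V'(1)\to\delta_N$. Fix $\rho$ and $\varepsilon>0$ with $V'(1)+\varepsilon<\delta$.

*Placing the zeros.* The measure $\mu=(\nabla^2\tau_\rho+\frac12)\,d(\text{area})/2\pi$ is a probability measure supported off $\Omega_\rho$. It is invariant under conjugation and under $U$. Up to a constant, $\tau_\rho(z)$ is the $\mu$-average of the logarithm of the chordal distance from $z$.

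Approximate $\mu$ weakly by $m$ equal atoms off $\Omega_\rho$, chosen in quadruples $w,\bar w,w',\bar w'$. Let $G_m$ be a real form with these zeros that is positive on $[0,\rho)$. Its transform has the same zeros, and the same nonzero value at the vector $(1,1/(1+\sqrt N))$, which $U$ fixes. So $\widehat G_m=G_m$.

After rescaling $G_m$, weak convergence gives $m^{-1}\ln|G_m|\to V$ locally uniformly in $\Omega_\rho$. It also gives

$$m^{-1}\ln|G_m|-\varphi\le\tau_\rho+o(1)\quad\text{uniformly on the sphere.}\tag{B1}$$

To see (B1), truncate the logarithmic kernel from below. The truncated potentials converge uniformly as $m\to\infty$, and by Dini's theorem their limits decrease uniformly to $\tau_\rho$ as the truncation is removed.

*Removing zeros from the positive axis.* Choose $\rho_1\in(1,\rho)$ and $\lambda$ such that $\tau_\rho(r)<\lambda<\tau_\rho(1)$ for all $r\ge\rho_1$. The form $R=x^2+(N-1)y^2$ is self-dual, and $\frac12\ln R=\varphi$ on the real axis. Put

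$$H_m=G_m+e^{\lambda m}R^{m/2},\qquad Q=H_m\,\Pi^{\lceil\varepsilon m\rceil}.$$

Then $\widehat Q=Q$. The first term of $H_m$ dominates exponentially near $z=1$. By (B1), the second dominates exponentially on a neighborhood of $[\rho_1,\infty]$. The first of these facts gives

$$\frac{Q'(1)}{Q(1)\deg Q}\le V'(1)+\varepsilon+o(1)<\delta .$$

*Checking the criterion.* Write $z=re^{i\theta}$ with $|\theta|\le\pi$, and let $\sigma(z)=\theta^2\min(r,1/r)$. We claim that

$$\begin{aligned}\ln|G_m(z)|&\le\ln G_m(r)+o(m)\,\sigma(z)&&(r\le\rho_1),\\ \ln|H_m(z)|&\le\ln H_m(r)+o(m)\,\sigma(z)&&(r\ge\rho_1).\end{aligned}$$

Near the relevant real interval, $m^{-1}\ln|G_m|$ tends to $V$, and $m^{-1}\ln|H_m|$ tends to $\lambda+\frac12\ln|R|$. Each limit is no larger at $z$ than at $r$. Each error is harmonic, even in $\theta$, and tends to zero with all its derivatives.

Expand the error in $z$ near $0$, in $1/z$ near $\infty$, and in $\theta$ elsewhere. It changes by $o(1)\sigma(z)$ between $r$ and $z$, which proves the claim where $\sigma$ is small. Where $\sigma$ is bounded below, the claim follows from (B1) and (3).

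On the other hand, $\ln\Pi(r)-\ln|\Pi(z)|\ge b\,\sigma(z)$ for some $b>0$. For large $m$, the factor $\Pi^{\lceil\varepsilon m\rceil}$ therefore turns each error term into $-\frac12b\varepsilon m\,\sigma(z)$. For $r\le\rho_1$, the remaining summand of $Q$ has nonnegative coefficients.

Hence $|Q(z)|<Q(|z|)$ off the positive axis. Letting $r\to0$ and $r\to\infty$ in the same estimates shows that the two coefficients at each end are positive. A large power of $Q$ is the required form. ∎

## C. The Two Shadow Estimates

We prove (9). Define $\tilde r$ by $\tilde r\Lambda'(\tilde r)=\delta_-$, so that $\tilde r>r_*$. By (8), we may take $r_-$ so close to $r_*$ that

$$r_->r_a,\qquad \tilde r<r_0,\qquad (r_*/r_-)\,e^{\Psi(r_*)}\le\sqrt N.\tag{C1}$$

For high $j$, the function $r^je^{-n\Lambda(r)}$ increases on $(0,\tilde r]$, so $M$ is attained in $[\tilde r,1]$. Moreover, $E_{\rm hi}(r_*)\le(r_*/\tilde r)^{\delta_-n}E_{\rm hi}(\tilde r)$, and $\Lambda(r)-\delta_-\ln r$ has its strict minimum at $\tilde r$. Thus, for some $\gamma>0$,

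$$E_{\rm hi}(r_*)\,e^{-n\Psi(r_*)}\le e^{-\gamma n}M.\tag{C2}$$

*The residue identity.* Choose $l\in\{0,1,2\}$ and an integer $m$ with $hm=n+2+l\deg I$. This is possible because $n$ is even in the binary case. The differential

$$\omega=e^{-n\Psi}\Delta^{n/h-m}I^l\,dz$$

is single-valued, being a positive multiple of $\Delta^{-m}I^le^{-naJ}dz$.

For any form $Y$ of degree $n$, homogeneity makes $Y\omega$ holomorphic on the sphere away from the vertices. So for rational $p$, the residues of $Yp\,\omega$ sum to zero. By invariance, the residue at a vertex $v$ is

$$\chi_v\operatorname{Res}_0\,(Y\circ g_v)(p\circ g_v)\,\omega,$$

where $\chi_0=1$ and $\chi_v$ is a root of unity of bounded order.

*The first estimate.* Let $j$ be low, and let $p$ be fixed and holomorphic on $0<|z|<1$. On the circle $|z|=r_j$, condition (5) shows that $|z^je^{-n\Psi}|$ has nondegenerate maxima exactly at the points $T^kr_j$. Its phase is stationary there, because $n\kappa(r_j)=j$. Laplace's method gives

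$$\operatorname{Res}_0\,z^jp\,\omega=\frac{b_jq_j}{\sqrt n}\Big(p(r_j)+\sum_{k=1}^{c-1}\epsilon_{jk}\,p(T^kr_j)+o(1)\Big).\tag{C3}$$

Here $|\epsilon_{jk}|=1$, and the $b_j$ are independent of $p$ and lie between two positive constants. The error is uniform in $j$, since $r_j$ stays in the compact interval $[r_-,r_0]$.

Let $\Sigma=[r_-,r_-']$. Its images under $\mathcal G$ are disjoint arcs, one inside each edge. Prescribe the following values on them:

- On $\Sigma$, take $1$ if $K\ge2$. If $K=1$, take the linear function equal to $1$ at $r_0$ and $0$ at $r_*$.
- On $T\Sigma=g_w\Sigma$, take $\overline{\chi_w}/4$.
- On all other arcs, take $0$.

By Runge's theorem, a polynomial $p$ in $1/z$ matches these values to within any $\eta>0$. Finitely many such $p$ serve all lengths.

Apply the residue identity with $Y=A$, and take real parts. Up to $O(\eta)E_j$, the contributions of a low weight $j$, in units of $b_jq_j/\sqrt n$, are as follows.

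- Vertex $0$ gives at least $\frac34A_j$.
- Vertex $1$ gives at least $-\frac12A_j$. If $K\ge2$, this holds because $\widehat A_j=A_j/K$. If $K=1$, only $j=0$ occurs, and the prescribed value at $r_0'=r_*$ is zero.
- Vertex $w$ gives $\frac14S_j$.
- The other vertices give zero.

For low $j$ we have $E_j\le2A_j+S_j$. So for small $\eta$, the low weights contribute at least a positive constant times $L/\sqrt n$.

For the high weights, integrate over $|z|=r_*$. By (5) and (C2), they contribute $O(e^{-\gamma n}M)$. The total is zero, which proves the first estimate in (9).

*The second estimate.* Let $Y$ be $A$, $\widehat A$ or $S$. It suffices to show, uniformly for $\zeta\in[\tilde r,1]$, that

$$Y_{\rm hi}(\zeta)\,e^{-n\Lambda(\zeta)}=O(n)\,(L+e^{-\gamma n}M).\tag{C4}$$

Suppose first that $\zeta\ge r_0$, so that $0\le\zeta'\le r_*$. By (1), the left side of (C4) is at most $N^{-n/2}E(r_*)$. The high weights contribute at most $e^{-\gamma n}M$ to this, by (C2) and (8). For low $j$,

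$$r_*^{\,j}/q_j=(r_*/r_j)^je^{n\Psi(r_j)}\le N^{n/2}.$$

This follows from (8) when $r_j\ge r_*$, and from (C1) when $r_j<r_*$, since $\Psi$ increases there. So the low weights contribute at most $L$, and (C4) holds.

Now suppose that $\tilde r\le\zeta\le r_0$, and apply the residue identity with $p=1/(z-\zeta)$. The pole of $p\circ g_v$ is at $\zeta$ for $v=0$, and at $\zeta'\ge r_*$ for $v=1$. For every other vertex it has modulus at least $1$, because the edge $[0,1]$ is at angular distance at least $\beta$ from that vertex.

For high weights, integrate over $|z|=r_*-1/n$. This circle encloses no pole of any $p\circ g_v$, and the integrals total $O(ne^{-\gamma n}M)$.

For each low $j$, use a circle whose radius is within $2/n$ of $r_j$ and which stays at least $1/n$ from the pole. By (5), these integrals total $O(nL)$. When such a circle encloses the pole, we must subtract the residue there. This happens only at the vertices $0$ and $1$.

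At vertex $0$, the subtracted residues cancel some low-weight terms of the residue of $Yp\,\omega$ at $\zeta$. The remaining terms are nonnegative, and they total at least a positive constant times $Y_{\rm hi}(\zeta)e^{-n\Psi(\zeta)}$.

At vertex $1$, the pole is enclosed only if $\zeta'\le r_j+2/n$. In that case $(\zeta')^j=O(r_j^{\,j})=O(q_jN^{n/2})$ by (8). By (7), these residues total

$$O\big(LN^{n/2}e^{-n\Psi(\zeta')}\big)=O\big(Le^{n\Lambda(\zeta)-n\Psi(\zeta)}\big).$$

Multiply the residue identity by $e^{n\Psi(\zeta)-n\Lambda(\zeta)}$, which is at most $1$ by (8). The result is (C4). ∎

## D. Checking the Circle Condition

Put $t=z^c$, and write $J=t^{-1}+\sum_{k\ge0}J_kt^k$. For qubits,

$$J=\frac{(1+3t)^3}{t(1-t)^2},\qquad J_k=16(4k-1)\le64k\quad(k\ge1).$$

For binary codes,

$$J=\frac{(1+14t+t^2)^3}{t(1-t)^4},\qquad J_1=769,\qquad J_k=\tfrac{256}3(8k^3+k)\quad(k\ge2),$$

so $J_k\le769k^3$ for $k\ge1$. Let $f_k=1/(hk)-aJ_k$ and $s=r^c$. Then

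$$\kappa(r)=\frac1h-c\Big(\frac as+\sum_{k\ge1}kf_ks^k\Big),\tag{D1}$$

$$\operatorname{Re}\Psi(re^{i\theta})-\Psi(r)=\sum_{k\ge1}f_ks^k(1-\cos kc\theta)-\frac as(1-\cos c\theta).$$

We use the following parameters, with $s_a=r_a^c$. The last four rows are rounded.

| | Qubit | Binary |
|---|---|---|
| $a$ | $1/6750$ | $3.77\times10^{-7}$ |
| $r_a$ | $0.146$ | $0.197$ |
| Upper bound $s_b$ on $(r_a')^c$ | $0.36$ | $0.21$ |
| $f_1$ | $0.3262222$ | $0.1663768$ |
| $f_1s_a^2-a$ | $7.8\times10^{-8}$ | $4.2\times10^{-10}$ |
| $r_a\Lambda'(r_a)$ | $0.30459$ | $0.16458$ |
| $\kappa(r_a)$ | $0.30525$ | $0.16466$ |

The last row needs only the terms $k\le3$ of (D1), since the rest contribute less than $10^{-6}$. This gives (6).

For (5), note that $f_k\ge0$ for $k\le6$ in the qubit case, and for $k\le4$ in the binary case. For $s\le s_b$, comparison with a geometric series bounds the remaining terms in the two cases:

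$$64a\sum_{k\ge7}k^3s^k\le\frac{64a\cdot7^3s^7}{1-0.54}\le2s^5,\qquad 769a\sum_{k\ge5}k^5s^k\le\frac{769a\cdot5^5s^5}{1-0.53}\le2s^5 .$$

Since $1-\cos k\phi\le k^2(1-\cos\phi)$, it follows that

$$\operatorname{Re}\Psi(re^{i\theta})-\Psi(r)\ge\frac{f_1s^2-a-2s^6}{s}\,(1-\cos c\theta).$$

The numerator is concave in $s^2$. It is positive at $s_a$, where $2s_a^6$ is below $2\times10^{-10}$ for qubits and below $10^{-16}$ for binary codes. At $s_b$ it exceeds $0.007$ in both cases. It is therefore positive on all of $[s_a,s_b]$, which proves (5). ∎
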